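\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[left=3.2cm,top=3cm,right=3.2cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notn}[thm]{Notation}
\newtheorem{context}[thm]{Context}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\MHod}{M{\rm Hodge}}
\newcommand{\MHig}{M{\rm Higgs}}
\newcommand{\MdR}{M{\rm de\,Rham}}
\DeclareMathOperator{\Hom}{Hom}
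\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{\textbf{A logarithmic Non Abelian Hodge Theorem\\ in every dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a smooth complex projective variety and a simple normal crossing divisor on it. We prove that the moduli spaces of semistable logarithmic Higgs bundles and of semistable logarithmic connections with vanishing Chern classes are homeomorphic. The dimension, the rank and the residues are arbitrary, and the homeomorphism preserves residues and singularities. This follows from a result in families: the logarithmic Hodge moduli space is flat over the affine line of the base, and is a topological fiber bundle over it. We apply this to extend Simpson's isosingularity principle to every local system on a smooth quasiprojective variety. We also obtain specialization isomorphisms on \'etale cohomology in mixed characteristic, away from finitely many primes.
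\end{abstract}

\begin{footnotesize}
2020 Mathematics Subject Classification: 14D20 (primary), 14D07, 14D23, 14F20 (secondary)
\end{footnotesize}

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $X$ be a smooth connected complex projective variety. By the Non Abelian Hodge Theorem (NAHT) of Corlette, Donaldson, Hitchin and Simpson, the moduli space of semistable Higgs bundles on $X$ with vanishing Chern classes is homeomorphic to the moduli space of flat connections of the same rank \cite{Sim94b}. These spaces are the fibers at $t=0$ and $t=1$ of the Hodge moduli space, which classifies $t$-connections. They may be singular, reducible and nonreduced. Simpson proved that they nevertheless have the same singularities, and that the Hodge moduli space is flat and \'etale locally a product over the affine line \cite[\S10]{Sim94b}, \cite[\S9]{Sim97}.

Now allow logarithmic poles along a simple normal crossing divisor $D$. For curves, and for coprime rank and degree, de Cataldo and Fernandez Herrero \cite{dCH22} showed that the Hodge moduli space is smooth over the affine line, over any Noetherian base. They deduced that its Higgs and de Rham fibers have the same cohomology. They read this as the trace in cohomology of a logarithmic NAHT that was not available, and noted that harmonic theory does not obviously supply one, even over $\C$.

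There are two difficulties. The correspondence of Simpson and Mochizuki \cite{Sim90, Moc06, Moc09} mixes residue eigenvalues with parabolic weights, so it does not preserve the class of objects with trivial parabolic structure. Moreover, in dimension at least two deformations are obstructed. Smoothness then fails, and a priori the Hodge moduli space could have whole components lying over $t=0$.

In this paper, we prove a logarithmic NAHT in every dimension and rank, with no condition on the residues.

The closest earlier results are the following. When the residues are nilpotent, the harmonic correspondence does preserve trivial parabolic structures. On this locus Bakker, Brunebarbe and Tsimerman \cite{BBT24} proved that it is a continuous bijection of moduli spaces, and a homeomorphism for curves. Tran \cite{Tra26a} showed that it is a homeomorphism in all dimensions. Formal neighborhoods of such points are compared by means of mixed twistor structures in \cite[\S8]{BBT24} and, for curves, in \cite{Tra26b}. Mixed Hodge structures on the deformation rings of variations of Hodge structure are constructed in \cite{ES11, Lef19, BBT24}. For smooth moduli problems, topological triviality can be obtained from Ehresmann's theorem on a compactification, as in \cite{HT03}. The paper \cite{dCHI23} proves equisingularity and topological triviality results for good moduli spaces of smooth stacks. We are not aware of an earlier proof of the flatness, or of the topological triviality, of the whole logarithmic Hodge moduli space in dimension greater than one.

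Fix $(X,D)$ as above, an ample line bundle on $X$, and a rank $r$. Let $\tau:\MHod\to\A^1$ be the moduli space of semistable integrable logarithmic $t$-connections on vector bundles of rank $r$ with vanishing rational Chern classes. Let $\MHig$ and $\MdR$ be its fibers at $0$ and $1$.

\begin{thm}[Logarithmic NAHT]\label{thm:naht}
The morphism $\tau$ is flat, and there is a homeomorphism $\MHig\times\C\simeq\MHod$ over $\C$. Given a finite subset $Y\subset D$, it can be chosen so that the resulting homeomorphism
\[
\MHig\xrightarrow{\ \simeq\ }\MdR
\]
has the following properties.
\begin{enumerate}[(a)]
\item Corresponding polystable objects have conjugate residues at every point of $Y$, and isomorphic automorphism groups.
\item The completed local rings at corresponding points are isomorphic.
\end{enumerate}
\end{thm}

In particular, the Higgs and de Rham moduli spaces with the same prescribed residue eigenvalues are homeomorphic, whatever these eigenvalues are, and so are their stable loci.

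Theorem \ref{thm:naht} is a special case of a statement about the moduli stack in families. Let $(X,D)$ vary over a smooth complex variety $S$, with marked sections $y_1,\dots,y_m$ (Context \ref{ctx:marked}). The Hodge moduli stack is a quotient $[R/G]$, where $G=\GL_r^m$ and the scheme $R\to\A^1_S$ parametrizes objects framed at the marked sections. The residues at these sections define a morphism $\res:R\to\fr$ to a vector space of tuples of matrices.

\begin{thm}\label{thm:family}
Let $s\in S(\C)$, and let $R_0$ be the fiber of $R$ over $(0,s)\in\A^1_S$.
\begin{enumerate}[(1)]
\item Every closed point of $R$ above $s$ has an \'etale neighborhood which is also \'etale over $R_0\times\A^1_S$, compatibly with the morphisms to $\A^1_S\times\fr$. In particular, the Hodge moduli stack and space are flat over $\A^1_S$.
\item For a small ball $\Delta\subset S(\C)$ around $s$, there is a $G$-equivariant homeomorphism
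\[
\Theta: R_0\times\C\times\Delta\xrightarrow{\ \simeq\ }R|_{\C\times\Delta}
\]
over $\C\times\Delta$ which commutes with $\res$. It descends to the moduli spaces. Both for $R$ and for the moduli space, the fibers over $\C\times\Delta$ have isomorphic completed local rings at corresponding points.
\end{enumerate}
\end{thm}

Thus the topology and the singularities of $\MHig$ are also deformation invariants of $(X,D)$. The theorem has a version equivariant under a finite group (Proposition \ref{prop:equivariant}).

The proof has three steps. We first work at a fixed point of the $\Gm$-action. Its stable summands come from variations of Hodge structure, and we build from them a tower of variations of mixed Hodge structure. The associated Higgs bundles form a pro-projective generator of the category in which all infinitesimal deformations of the fixed point lie. Deligne's splitting lifts this generator to a $t$-connection, together with all its endomorphisms, and with constant residues. This trivializes the completed local ring without any computation of obstructions. Next, the $\Gm$-action spreads the local product structure to all points, and isomonodromy spreads it along $S$. Finally, we patch the resulting local vector fields on a compactification and integrate them.

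Several of these devices are borrowed. The use of Deligne's splitting to identify a filtered algebra with its associated graded goes back to Morgan \cite{Mor78}; see also \cite{ES11, BBT24}. Universal extensions of variations appear in \cite{HZ87, Hai98, DE20}, and iterated universal extensions are standard in noncommutative deformation theory \cite{Kaw18}. The reduction to fixed points is modeled on the degeneration argument of \cite{dCH22}. The compactification is that of Simpson \cite{Sim97}; see also \cite{dC21}.

We give two applications. The first, Theorem \ref{thm:betti}, concerns an \emph{arbitrary} representation of the fundamental group of a smooth quasiprojective variety. It need not be semisimple, and its local monodromy need not be quasi-unipotent. We show that the representation scheme has the same singularity at this point as a scheme of equivariant logarithmic Higgs bundles.

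The second, Theorem \ref{thm:sp}, concerns families over a base of finite type over $\Z$. Away from finitely many primes, the Higgs and de Rham moduli spaces have canonically isomorphic \'etale cohomology rings, and specialization from characteristic zero is an isomorphism. For these primes, this extends the unfiltered comparison of \cite{dCH22} to singular moduli spaces in every dimension.

Two limitations should be stated. Our homeomorphism depends on choices, and we do not claim that it agrees with the harmonic one on the locus of nilpotent residues. We also give no bound for the primes excluded in Theorem \ref{thm:sp}.

\section{Logarithmic moduli stacks and spaces}\label{sec:moduli}

\subsection{Setup and conventions}

A \emph{pair} over a Noetherian scheme $B$ consists of a smooth projective morphism $X\to B$ with geometrically connected fibers of dimension $n\geq1$, and a relative simple normal crossing divisor $D=\sum D_j$. We fix a relatively ample line bundle $\cO(1)$, which we use to define degrees and slope semistability. We also fix the rank $r$.

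Let $t$ be the coordinate of $\A^1_B$, and let $T$ be an $\A^1_B$-scheme. A \emph{logarithmic $t$-connection} on a coherent sheaf $E$ on $X_T$ is an $\cO_T$-linear map
\[
\nabla:E\to E\otimes\Omega^1_{X_T/T}(\log D),\qquad \nabla(fe)=f\nabla e+t\,e\otimes df,\qquad \nabla^2=0 .
\]
It is a Higgs field if $t=0$, and a connection if $t=1$. Its residue along $D_j$ is an endomorphism of $E|_{D_j}$. We often drop the word ``logarithmic'' and the symbol $\nabla$. Over $\C$, Chern classes are taken in $H^*(X,\Q)$, and topological statements refer to complex points with the classical topology.

We use the following result of Langer \cite[Thms.~2.1, 2.2]{Lan22}. It is stated there for pairs in characteristic $p\ge r$ that lift to $W_2$. The complex case follows by spreading out, since semistability is an open condition.

\begin{thm}[Langer]\label{thm:langer}
Let $(X,D)$ be a pair over $\C$. Let $E$ be a slope semistable torsion-free logarithmic Higgs sheaf or connection with $c_1(E)=0$. Then all Chern classes of $E$ vanish if and only if $E$ is locally free and $c_2(E)\cdot c_1(\cO(1))^{n-2}=0$. In this case, if $E'\subset E$ is a saturated $\nabla$-stable subsheaf of degree zero, then $E'$ and $E/E'$ are locally free with vanishing Chern classes.
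\end{thm}

For $n=1$ the condition on $c_2$ is void and the statement is clear. The theorem implies that semistable Higgs bundles with vanishing Chern classes form an abelian category of finite length. Kernels and cokernels are those of the underlying sheaves, so every morphism has constant rank. The simple objects are the stable ones. The same holds for connections. It also follows that slope and Gieseker semistability agree for these objects.

\subsection{The Hodge moduli space and its $\Gm$-action}\label{subs:hodge}

\begin{context}
Until the end of \S\ref{sec:top}, $(X,D)$ is a pair over a smooth complex variety $S$.
\end{context}

\begin{defn}
We denote by $\cM\to\A^1_S$ the stack of logarithmic $t$-connections on vector bundles of rank $r$ whose geometric fibers are semistable and have vanishing Chern classes.
\end{defn}

By Theorem \ref{thm:langer}, $\cM$ is open and closed in the stack of Gieseker semistable $t$-connections with the Hilbert polynomial of $\cO^{\oplus r}$. By \cite[Thm.~4.7]{Sim94a} and \cite[Thm.~1.1]{Lan21}, it has a quasiprojective good moduli space
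\[
\tau:M=\MHod\longrightarrow\A^1_S .
\]
The formation of $M$ commutes with base change, and its closed points correspond to polystable objects. The group $\Gm$ acts by $\lambda\cdot(t,E,\nabla)=(\lambda t,E,\lambda\nabla)$. We need three known properties of this action.
\begin{enumerate}[(M1)]
\item $M$ carries an $S$-ample $\Gm$-linearized line bundle. Indeed, the polarization coming from Geometric Invariant Theory is made of determinants of cohomology of twists of $E$, which do not involve $\nabla$.
\item For every point $x\in M$, the limit $\lim_{\lambda\to0}\lambda\cdot x$ exists \cite[Thm.~5.5]{Lan14}.
\item The fixed locus is proper over $S$. It is closed in the preimage of the zero section under the Hitchin morphism, which is proper \cite[Thm.~3.8]{Lan14}, \cite[\S5]{Lan21}.
\end{enumerate}

Simpson's compactification theorem \cite[Thm.~11.2]{Sim97} states the following. In a quasiprojective $S$-scheme with a $\Gm$-action satisfying (M1)--(M3), the points with no limit as $\lambda\to\infty$ form an open subset, and this subset has a geometric quotient which is proper over $S$. We apply it to $M\times\A^1$, where the new coordinate $w$ has weight one.

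\begin{notn}\label{notn:bar}
Let $M^*\subset M\times\A^1$ be this open subset, and set $\overline M:=M^*/\Gm$. The scheme $\overline M$ is proper over $S$. It contains $M=\{w\neq0\}/\Gm$ as an open subscheme, whose complement is the image of $M^*\cap\{w=0\}$.
\end{notn}

\subsection{Frames and residues}

\begin{context}\label{ctx:marked}
We fix disjoint sections $y_1,\dots,y_m$ of $X\to S$, with $m\ge1$. We assume that, for all $a$ and $j$, the section $y_a$ is either contained in $D_j$ or disjoint from it. Such sections exist \'etale locally on $S$.
\end{context}

Let $R\to\cM$ be the torsor under $G:=\GL_r^m$ of frames of the bundle at the $y_a$. Since morphisms have constant rank, an automorphism that is the identity at $y_1$ is the identity. Hence $R$ is an algebraic space. The morphism $R\to M$ is cohomologically affine, hence affine \cite[Prop.~3.3]{Alp13}. Thus $R$ is a scheme and $R\to M$ is a good quotient by $G$. The closed orbits are those of the polystable objects.

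\begin{notn}
Let $\fr:=\prod\mathfrak{gl}_r$, with one factor for each $(a,j)$ such that $y_a\subset D_j$. The residues, written in the frames, define $\res:R\to\fr$. This morphism is $G\times\Gm$-equivariant, where $G$ acts on $\fr$ by conjugation and $\Gm$ by scaling. We set $\Pi:=\cO(\A^1\times\fr)$.
\end{notn}

\begin{context}\label{ctx:group}
When a finite group $\Gamma$ is mentioned, it acts on $X$ over $S$, linearizes $\cO(1)$, preserves $D$, and permutes the marked sections. Then $G\rtimes\Gamma$ acts on $R$ and on $\fr$, and $\Gamma$ acts on $M$ and on $\overline M$.
\end{context}

Suppose that the marked sections form a single free $\Gamma$-orbit. Since framed objects have no automorphisms, the fixed subscheme $R^\Gamma$ then parametrizes $\Gamma$-equivariant objects with a frame at $y_1$.

\section{Variations of mixed Hodge structure and $t$-connections}\label{sec:vmhs}

In this section $S=\Spec\C$ and $U:=X\setminus D$. For Higgs bundles $E$ and $E'$, we write $\Ext^i(E,E')$ for the hypercohomology of the Higgs complex $E^\vee\otimes E'\otimes\Omega^\bullet_X(\log D)$. Thus $\Ext^0=\Hom$, and there are long exact sequences in both variables.

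\subsection{Results from Hodge theory}\label{subs:facts}

A \emph{real variation} is an admissible graded-polarizable variation of real mixed Hodge structure on $U$ with unipotent local monodromy along $D$. A \emph{complex variation} is a real variation $V$ with a homomorphism of $\mathbb R$-algebras $\C\to\End(V)$. Complex mixed Hodge structures are defined in the same way; cf.\ \cite[Appendix]{DV22}.

The action makes $V$ a complex local system. We identify it with the summand of $V\otimes_{\mathbb R}\C$ on which the two actions of $\C$ agree, and give it the induced Hodge filtration $F$. Tensor products and duals over $\C$ are direct summands of those over $\mathbb R$. The facts below are therefore consequences of their real counterparts.

A complex mixed Hodge structure $H$ has Deligne's grading
\[
H=\bigoplus_p H^{(p)},\qquad H^{(p)}:=\bigoplus_q I^{p,q},\qquad F^pH=\bigoplus_{p'\ge p}H^{(p')}.
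\]
It is functorial and compatible with tensor products; see \cite[1.2.11]{Del71} and \cite{Mor78}. Let $V$ be a complex variation, and let $(\overline V,\nabla)$ be its canonical extension to $X$, with nilpotent residues.

\begin{enumerate}[(H1)]
\item The Hodge filtration extends to a filtration of $\overline V$ by subbundles satisfying Griffiths transversality. We write $\Gr V$ for the associated graded Higgs bundle, with its grading forgotten. The functor $\Gr$ is exact and commutes with tensor products and duals \cite{SZ85, Kas86}.

\item Fix $y\in X$ and local coordinates at $y$ adapted to $D$. The fiber $\overline V_y$ carries a limit mixed Hodge structure with Hodge filtration $F_y$. It is functorial, it is compatible with tensor products, and it is the given structure when $V$ is constant. Each residue at $y$ has type $(-1,-1)$, so it maps $\overline V_y^{(p)}$ to $\overline V_y^{(p-1)}$ \cite{SZ85, Kas86}.

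\item The groups $H^i(U,V)$ carry functorial mixed Hodge structures, compatibly with tensoring by constant variations. The inclusion of the constant variation $H^0(U,V)$ in $V$ is a morphism of variations. The Hodge filtration on $H^i(U,V)$ is induced by the filtered complex $\overline V\otimes\Omega^\bullet_X(\log D)$, whose spectral sequence degenerates at $E_1$ \cite[2.14, 3.11, 3.27]{Sai90}. In particular, functorially in the variations $V$ and $V'$,
\begin{equation}\label{eq:degen}
\Gr_F H^i(U,V^\vee\otimes V')=\Ext^i(\Gr V,\Gr V').
\end{equation}

\item Call a class in $H^1(U,V^\vee\otimes V')$ a \emph{Hodge class} if it is the image of $1$ under a morphism of complex mixed Hodge structures with source $\C$. Every Hodge class is the class of an extension of $V$ by $V'$ in the category of complex variations.
\end{enumerate}

We recall why (H4) holds; see also \cite[\S4]{DE20}. Admissible variations are the smooth mixed Hodge modules \cite[3.27]{Sai90}, and these are closed under extensions. By adjunction, extensions of the unit object by a variation $W$ are classified by $\Hom(\C,R\Gamma(U,W)[1])$ in the derived category of mixed Hodge structures. Since $\Ext^2$ vanishes for mixed Hodge structures, this group surjects onto $\Hom(\C,H^1(U,W))$. Take $W=V^\vee\otimes V'$, tensor the extension with $V$, and push it out along $V\otimes W\to V'$.

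Our only input from harmonic theory is the following.

\begin{thm}[Simpson, Mochizuki]\label{thm:moch}
Let $E$ be a stable logarithmic Higgs bundle with vanishing Chern classes whose isomorphism class is fixed by $\Gm$. Then $E\simeq\Gr T$ for a pure complex variation $T$.
\end{thm}

By \cite[Thm.~1.4, \S10.1]{Moc06}, $E$ has a pluriharmonic metric adapted to the trivial parabolic structure, and this metric comes from a polarized complex variation of Hodge structure. The residues of $E$ are nilpotent. The local analysis of \cite{Sim90} on discs transverse to $D$ then shows that the local monodromy is unipotent and that $E$ is the graded bundle of the canonical extension.

\subsection{Lifting morphisms of Higgs bundles}

\begin{notn}
For a complex variation $V$, we set
\[
\widetilde V:=\sum_p t^{-p}F^p\overline V[t]\ \subset\ \overline V[t,t^{-1}].
\]
With the operator $t\nabla$, this is a $t$-connection on a vector bundle on $X\times\A^1$, and $\widetilde V/t\widetilde V=\Gr V$.
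\end{notn}

The next lemma lifts \emph{all} morphisms of Higgs bundles, including those that do not come from morphisms of variations.

\begin{lemma}\label{lemma:lift}
For complex variations $V$ and $V'$ there are $\C$-linear maps
\[
\Hom(\Gr V,\Gr V')\longrightarrow\Hom(\widetilde V,\widetilde V'),\qquad f\mapsto\widetilde f,
\]
with the following properties.
\begin{enumerate}[(a)]
\item They preserve identities and composition, and $\widetilde f$ reduces to $f$ modulo $t$.
\item For $y\in X$ there are isomorphisms $\widetilde V_y\simeq(\Gr V)_y[t]$, equal to the identity modulo $t$. Under them, $\widetilde f_y$ and the residues of $\widetilde V$ are the $\C[t]$-linear extensions of $f_y$ and of the residues of $\Gr V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H(V,V'):=H^0(U,V^\vee\otimes V')$ be the space of morphisms of local systems. By (H3), composition is a morphism of mixed Hodge structures, and evaluation $H(V,V')\otimes V\to V'$ is a morphism of variations. Deligne's grading and \eqref{eq:degen} give isomorphisms
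\[
H(V,V')=\bigoplus_pH(V,V')^{(p)}\xrightarrow{\ \simeq\ }\Gr_FH(V,V')=\Hom(\Gr V,\Gr V').
\]
An element $\varphi\in H(V,V')^{(p)}$ maps $F^q\overline V$ to $F^{p+q}\overline V'$, and its image $f$ is the induced map of degree $p$ on the graded bundles. Set $\widetilde f:=t^{-p}\varphi$, and extend by linearity. This is a morphism of $t$-connections $\widetilde V\to\widetilde V'$ which reduces to $f$. Composition adds the degrees $p$, so (a) holds.

For (b), we use the grading of the limit mixed Hodge structure. We have
\[
\widetilde V_y=\bigoplus_q t^{-q}\,\overline V_y^{(q)}[t],
\]
and we identify $t^{-q}\overline V_y^{(q)}$ with $\Gr_F^q\overline V_y$. Let $e\in\overline V_y^{(q)}$, let $\varphi$ be as above, and let $N$ be a residue of $\overline V$ at $y$. By (H2), applied to the evaluation morphism, $\varphi(e)$ is homogeneous of degree $p+q$. By (H2) again, $N(e)$ is homogeneous of degree $q-1$. The equalities
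\[
\widetilde f(t^{-q}e)=t^{-(p+q)}\varphi(e),\qquad (tN)(t^{-q}e)=t^{-(q-1)}N(e)
\]
now show that both operators are constant in $t$.
\end{proof}

\subsection{A tower of universal extensions}

\begin{context}\label{ctx:fixed}
Let $E_1,\dots,E_c$ be pairwise nonisomorphic stable Higgs bundles with vanishing Chern classes, each of them fixed by $\Gm$ up to isomorphism.
\end{context}

\begin{lemma}\label{lemma:tower}
There is a sequence $P_0\leftarrow P_1\leftarrow\cdots$ of complex variations such that the Higgs bundles $Q_\nu:=\Gr P_\nu$ have the following properties, for all $\nu$ and $i$.
\begin{enumerate}[(a)]
\item $Q_0=\bigoplus E_i$. The morphism $Q_{\nu+1}\to Q_\nu$ is surjective, and its kernel is a direct sum of copies of $E_1,\dots,E_c$.
\item The map $\Hom(Q_\nu,E_i)\to\Hom(Q_{\nu+1},E_i)$ is bijective.
\item The map $\Ext^1(Q_\nu,E_i)\to\Ext^1(Q_{\nu+1},E_i)$ is zero.
\end{enumerate}
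\end{lemma}

\begin{proof}
Write $E_i=\Gr T_i$ by Theorem \ref{thm:moch}. By \eqref{eq:degen} and Schur's lemma, $H^0(U,T_j^\vee\otimes T_i)$ is $\C$ if $i=j$, and is zero otherwise. Set $P_0:=\bigoplus T_i$. Given $P_\nu$, set
\[
H_i:=H^1(U,P_\nu^\vee\otimes T_i),\qquad K_\nu:=\bigoplus_i H_i^\vee\otimes T_i .
\]
The element $\sum_i{\rm id}_{H_i}$ of $H^1(U,P_\nu^\vee\otimes K_\nu)=\bigoplus_iH_i^\vee\otimes H_i$ is a Hodge class. By (H4), it is the class of an extension of complex variations
\[
0\to K_\nu\to P_{\nu+1}\to P_\nu\to0 .
\]
Consider the long exact sequence obtained by applying $H^*(U,(-)^\vee\otimes T_i)$. Its first connecting map goes from $H^0(U,K_\nu^\vee\otimes T_i)=H_i$ to $H_i$, and is the identity up to sign. Hence
\[
H^k(U,P_\nu^\vee\otimes T_i)\longrightarrow H^k(U,P_{\nu+1}^\vee\otimes T_i)
\]
is bijective for $k=0$ and zero for $k=1$. These are morphisms of mixed Hodge structures, so the same holds after applying $\Gr_F$. By \eqref{eq:degen}, this gives (b) and (c). Part (a) follows from (H1).
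\end{proof}

\section{Local triviality of the Hodge moduli stack}\label{sec:local}

We keep $S=\Spec\C$ until \S\ref{subs:families}.

\subsection{Deformations of a fixed point}

In Context \ref{ctx:fixed}, let $\cC$ be the abelian category of Higgs bundles that are iterated extensions of $E_1,\dots,E_c$. We deform all objects of $\cC$ to $t$-connections at once.

\begin{prop}\label{prop:functor}
For $k\ge1$ there are exact $\C$-linear functors $\Psi_k$ from $\cC$ to the category of coherent sheaves with $t$-connection on $X\times\Spec\C[t]/(t^k)$. They have the following properties, naturally in $L\in\cC$.
\begin{enumerate}[(a)]
\item $\Psi_1(L)=L$ and $\Psi_{k+1}(L)/t^k=\Psi_k(L)$.
\item For $j<k$, multiplication by $t^j$ induces an isomorphism $L\simeq t^j\Psi_k(L)/t^{j+1}\Psi_k(L)$.
\item For $y\in X$ there are isomorphisms $\Psi_k(L)_y\simeq L_y[t]/(t^k)$, compatible as $k$ varies and equal to the identity for $k=1$. They identify the residues of $\Psi_k(L)$ with the linear extensions of the residues of $L$.
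\end{enumerate}
\end{prop}

\begin{proof}
With the notation of Lemma \ref{lemma:tower}, define
\[
h(L):=\colim_\nu\Hom(Q_\nu,L).
\]
The transition maps are injective. By Lemma \ref{lemma:tower}(c) and induction on the length of $L$, we have $\colim_\nu\Ext^1(Q_\nu,L)=0$. Hence $h$ is exact. By Lemma \ref{lemma:tower}(b), we have $h(E_i)=\C$. Hence $h(L)=0$ only if $L=0$, and so $h$ detects exact sequences and isomorphisms.

Say that $L$ has \emph{depth at most $\nu$} if it has a filtration with $\nu+1$ semisimple graded pieces. For example, $Q_\nu$ has depth at most $\nu$. We claim that
\begin{equation}\label{eq:depth}
h(L)=\Hom(Q_\nu,L)\qquad\text{if $L$ has depth at most $\nu$.}
\end{equation}
For $\nu=0$ this is Lemma \ref{lemma:tower}(b). For $\nu>0$, choose a semisimple $L'\subset L$ such that $L/L'$ has depth at most $\nu-1$. Let $f\in h(L)$. By induction, its image in $h(L/L')$ is a morphism $Q_{\nu-1}\to L/L'$. The obstruction to lifting this morphism to $L$ lies in $\Ext^1(Q_{\nu-1},L')$, and it vanishes after pulling back to $Q_\nu$. So there is $g:Q_\nu\to L$ with $f-g\in h(L')=\Hom(Q_0,L')$. This proves \eqref{eq:depth}.

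Let $\Lambda_\nu:=\End(Q_\nu)$. This is a finite dimensional algebra, and $h(Q_\nu)=\Lambda_\nu$. By \eqref{eq:depth}, every endomorphism of $Q_{\nu+1}$ descends to $Q_\nu$, which gives a homomorphism $\Lambda_{\nu+1}\to\Lambda_\nu$. If $L$ has depth at most $\nu$, then $h(L)$ is a right $\Lambda_\nu$-module, compatibly with these homomorphisms.

Let $N$ be a finite right $\Lambda_\nu$-module. A presentation of $N$ exhibits $N\otimes_{\Lambda_\nu}Q_\nu$ as the cokernel of a morphism between finite sums of copies of $Q_\nu$. So it belongs to $\cC$, and the exactness of $h$ gives $h(N\otimes_{\Lambda_\nu}Q_\nu)=N$. Since $h$ detects isomorphisms and exact sequences, we obtain two facts.
\begin{enumerate}[(i)]
\item If $L$ has depth at most $\nu$, then evaluation $h(L)\otimes_{\Lambda_\nu}Q_\nu\to L$ is an isomorphism.
\item The functor $N\mapsto N\otimes_{\Lambda_\nu}Q_\nu$ is exact. That is, $Q_\nu$ is a sheaf of flat left $\Lambda_\nu$-modules.
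\end{enumerate}

By Lemma \ref{lemma:lift}(a), the algebra $\Lambda_\nu$ acts on the $t$-connection $\widetilde P_\nu$, and this lifts its action on $Q_\nu$. For $L$ of depth at most $\nu$, we define
\[
\Psi_k(L):=h(L)\otimes_{\Lambda_\nu}\bigl(\widetilde P_\nu/t^k\widetilde P_\nu\bigr).
\]
The graded pieces of the $t$-adic filtration of $\widetilde P_\nu/t^k\widetilde P_\nu$ are copies of $Q_\nu$, which is flat over $\Lambda_\nu$ by (ii). Hence $\widetilde P_\nu/t^k\widetilde P_\nu$ is flat over $\Lambda_\nu$, and tensoring with $h(L)$ commutes with taking these graded pieces. Together with (i), this gives exactness, (a) and (b).

By Lemma \ref{lemma:lift}(a), the lift $\widetilde P_{\nu+1}\to\widetilde P_\nu$ of $Q_{\nu+1}\to Q_\nu$ is $\Lambda_{\nu+1}$-linear. It induces a morphism between the sheaves $\Psi_k(L)$ defined using $\nu+1$ and $\nu$, which is an isomorphism by (b). Thus $\Psi_k$ is independent of $\nu$. Finally, restriction to $y$ commutes with the tensor product, so (c) follows from Lemma \ref{lemma:lift}(b) and (i).
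\end{proof}

\begin{prop}\label{prop:formal}
Let $z\in R_0$ be a framed polystable Higgs bundle whose image in $M$ is fixed by $\Gm$. Then there is an isomorphism of $\Pi$-algebras
\[
\widehat\cO_{R,z}\simeq\widehat\cO_{R_0,z}[[t]].
\]
\end{prop}

\begin{proof}
Let $E$ be the Higgs bundle underlying $z$, and let $E_1,\dots,E_c$ be its distinct stable summands. The divisible group $\C^*$ permutes their isomorphism classes, so it fixes each of them. We are therefore in Context \ref{ctx:fixed}.

Write $O:=\widehat\cO_{R,z}$ and $O_0:=O/tO=\widehat\cO_{R_0,z}$. Let $\fm$ be the maximal ideal of $O_0$, and let $A_k:=O_0/\fm^k$. Let $L_k$ be the universal Higgs bundle on $X\times\Spec A_k$. Viewed on $X$, it is an iterated extension of copies of $E$. So it is an object of $\cC$, on which $A_k$ acts by endomorphisms.

By functoriality, $\Psi_k(L_k)$ is a $t$-connection on $X\times\Spec A_k[t]/(t^k)$. Its reduction modulo $t$ is $L_k$, which is locally free of rank $r$ over $\cO_X\otimes A_k$. By Proposition \ref{prop:functor}(b) and the local criterion for flatness, $\Psi_k(L_k)$ is locally free of rank $r$. By Proposition \ref{prop:functor}(c), the frames of $L_k$ extend to frames of $\Psi_k(L_k)$ in which the residue matrices are unchanged.

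The functors $\Psi_k$ are right exact, so these framed families are compatible as $k$ grows. They are classified by a local homomorphism of $\Pi$-algebras
\[
\psi:O\longrightarrow\varprojlim_k A_k[t]/(t^k)=O_0[[t]],
\]
which is the identity modulo $t$. Since $O$ is $t$-adically complete, $\psi$ is surjective. Let $I$ be its kernel. Since $t$ is a nonzerodivisor on $O_0[[t]]$, the map $I/tI\to O/tO$ is injective. Its image is zero, because $\psi$ is injective modulo $t$. By Nakayama's lemma, $I=0$.
\end{proof}

\subsection{From the fixed points to the whole space}

We use Artin approximation in the following form \cite[Cor.~2.6]{Art69}. Let $Z$ be a complex scheme of finite type. Suppose that two $Z$-schemes of finite type have, at given closed points, completed local rings that are isomorphic over $Z$. Then these points have a common \'etale neighborhood over $Z$.

\begin{prop}\label{prop:absolute}
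The \'etale neighborhoods of Theorem \ref{thm:family}(1) exist when $S=\Spec\C$.
\end{prop}

\begin{proof}
Call a \emph{chart} a pair of \'etale morphisms $R\leftarrow W\to R_0\times\A^1$ over $\A^1\times\fr$. The group $G\times\Gm$ acts compatibly on $R$, on $R_0\times\A^1$ and on $\A^1\times\fr$, so a translate of a chart is a chart. The complement $Z\subset R$ of the images of all charts is therefore closed and $G\times\Gm$-stable.

Suppose that $Z$ is nonempty. Its image in $M$ is closed and $\Gm$-stable, so it contains a fixed point by (M2). Then $Z$ contains the closed $G$-orbit above this fixed point. But the points of this orbit lie in charts, by Proposition \ref{prop:formal} and Artin approximation. This is a contradiction.
\end{proof}

\subsection{Proof of the first assertion in Theorem \ref{thm:family}}\label{subs:families}

We return to a general smooth base $S$. Let $R_s\to\A^1$ be the fiber of $R$ over $s$. For an Artinian quotient $A$ of $\cO_{S,s}$, with maximal ideal $\fm_A$, we write $R_A:=R\times_S\Spec A$. The next lemma is the usual isomonodromic deformation, with frames.

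\begin{lemma}\label{lemma:isomon}
Over $\{t\ne0\}$ there is an isomorphism $R_A\simeq R_s\times\Spec A$ of schemes over $\Gm\times\fr\times\Spec A$ which restricts to the identity on $R_s$.
\end{lemma}

\begin{proof}
Cover $X_A$ by small affine open subsets, in such a way that each marked section lies in exactly one of them. On each, choose \'etale coordinates in which $D$ is a union of coordinate hyperplanes and the marked section, if there is one, maps to the origin. These coordinates identify the open subset, its divisor and its section with the trivial deformation. The transition automorphisms have the form $\exp(\delta_{\alpha\beta})$, with $\delta_{\alpha\beta}$ a section of the nilpotent Lie algebra $T_{X_s}(-\log D)\otimes\fm_A$.

Let $(E,\nabla)$ be a family of $t$-connections on $X_s$, parametrized by an $A$-scheme on which $t$ is invertible. Since $\nabla$ is integrable, $\delta\mapsto t^{-1}\nabla_\delta$ is an action of this Lie algebra on $E$. Hence the operators $\exp(t^{-1}\nabla_{\delta_{\alpha\beta}})$ cover the transition automorphisms, preserve $\nabla$, and satisfy the cocycle condition. Regluing $E$ with them gives a family of $t$-connections on $X_A$, and the inverse operators undo the construction. No regluing takes place at the marked sections, so frames and residues are unchanged.
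\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}(1)]
Let $\Spec\cB\subset R$ be an affine open subset. Write $\cB_A$ and $\cB_s$ for the coordinate rings of its intersections with $R_A$ and $R_s$. Let $T^1$ be the $\cB_s$-module of square-zero extensions of the $\Pi$-algebra $\cB_s$ by the module $\cB_s$. Its formation commutes with \'etale localization, and with the flat base change $\cO(\fr)\to\Pi$. So Proposition \ref{prop:absolute} shows that
\begin{equation}\label{eq:torsionfree}
\text{$t$ is a nonzerodivisor on $\cB_s$ and on $T^1$.}
\end{equation}

We construct compatible $\Pi$-algebra sections $\epsilon_A:\cB_s\to\cB_A$ of the reduction maps, for $A=\cO_{S,s}/\fm_s^\nu$, by induction on $\nu$. Let $A'\to A$ be one step of this tower, with kernel $J$, and suppose that $\epsilon_A$ is given.

The surjection $J\otimes_\C\cB_s\to J\cB_{A'}$ becomes injective after inverting $t$, by Lemma \ref{lemma:isomon}. By \eqref{eq:torsionfree} it is bijective. Pulling back $\cB_{A'}\to\cB_A$ along $\epsilon_A$ therefore gives a class $o\in J\otimes_\C T^1$, which vanishes if and only if $\epsilon_A$ lifts to $\cB_{A'}$.

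By Lemma \ref{lemma:isomon}, we may identify $\cB_{A'}[1/t]$ with $\cB_s[1/t]\otimes A'$, and hence $\cB_A[1/t]$ with $\cB_s[1/t]\otimes A$. The section $\epsilon_A$ then differs from the obvious section by a $\Pi\otimes A$-algebra automorphism which is the identity modulo $\fm_A$. Such an automorphism is the exponential of an element of ${\rm Der}_\Pi(\cB_s[1/t])\otimes\fm_A$, so it lifts to $A'$. Thus $o$ vanishes after inverting $t$. By \eqref{eq:torsionfree}, $o=0$. This completes the induction.

The map $\cB_s\otimes A\to\cB_A$ induced by $\epsilon_A$ is surjective, because it is so modulo the nilpotent ideal $\fm_A$. It is bijective after inverting $t$, hence bijective by \eqref{eq:torsionfree}. Passing to the limit, we find that $R$ and $R_s\times S$ have isomorphic completed local rings over $\A^1_S\times\fr$ at every closed point of $R_s$. By Artin approximation they have a common \'etale neighborhood there. Combining it with a chart from Proposition \ref{prop:absolute} gives the required neighborhood.

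Since $s$ is arbitrary, $R$ and $\cM$ are flat over $\A^1_S$. So is $M$, because its structure sheaf is a direct summand of the direct image of $\cO_R$.
\end{proof}

\section{Topological triviality}\label{sec:top}

\subsection{Flows on singular spaces}

Let $Z$ be a separated complex scheme of finite type, with a finite Zariski open cover $(Z_\alpha)$. Let $v_\alpha$ be a derivation of $\cO_{Z_\alpha}$. Let $(\chi_\alpha)$ be a smooth partition of unity on $Z(\C)$ subordinate to the cover; here a function is smooth if it is locally the restriction of a smooth function on an ambient affine space. An \emph{integral curve} of $\xi=\sum\chi_\alpha v_\alpha$ is a path $\gamma$ in $Z(\C)$ such that
\[
\frac{d}{d\sigma}f(\gamma(\sigma))=\sum_\alpha\chi_\alpha(\gamma(\sigma))\,(v_\alpha f)(\gamma(\sigma))
\]
for all local regular functions $f$.

\begin{lemma}\label{lemma:flow}
With this notation, the following hold.
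\begin{enumerate}[(a)]
\item Integral curves exist locally and are unique. They depend continuously on the initial point, and on parameters on which the $v_\alpha$ depend linearly.
\item If the $v_\alpha$ preserve the ideal of a closed subscheme, then an integral curve which meets this subscheme is contained in it.
\item Let $g:Z\to\A^e$ be a morphism such that $v_\alpha(g)=u$ for all $\alpha$, for some constant $u\in\C^e$. Let $\gamma:[0,1]\to Z(\C)$ be an integral curve. Then the fibers of $g$ through $\gamma(0)$ and $\gamma(1)$ have isomorphic analytic germs at these points.
\end{enumerate}
\end{lemma}

\begin{proof}
Near a given point, discard the indices $\alpha$ for which $\chi_\alpha$ vanishes nearby. Embed an affine neighborhood in $\C^N$, with equations $f_1,\dots,f_l$. Lift the $v_\alpha$ to polynomial vector fields, and extend the $\chi_\alpha$ locally to smooth functions. We obtain an ordinary differential equation in $\C^N$.

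Each $v_\alpha f_a$ is a combination of the $f_b$ with polynomial coefficients. Along a solution, the vector $(f_a)$ therefore satisfies a homogeneous linear differential equation. If it vanishes once, it vanishes identically. This proves (a), and (b) follows in the same way.

For (c), we may subdivide $[0,1]$ and assume that $\gamma$ stays in one such neighborhood. The time-dependent vector field $\sum\chi_\alpha(\gamma(\sigma))v_\alpha$ is holomorphic in the space variables, and it has $\gamma$ as a trajectory. Its time-one flow $\phi$ is biholomorphic near $\gamma(0)$. By the same linear equation, $(f_a\circ\phi)$ is obtained from $(f_a)$ by an invertible matrix of holomorphic functions. Thus $\phi$ is an isomorphism between the possibly nonreduced germs $(Z,\gamma(0))$ and $(Z,\gamma(1))$. Since $\sum\chi_\alpha=1$, it satisfies $g\circ\phi=g+u$ on $Z$.
\end{proof}

\subsection{Proof of the second assertion in Theorem \ref{thm:family}}

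We prove the following equivariant form. The case $\Gamma=1$ is Theorem \ref{thm:family}(2).

\begin{prop}\label{prop:equivariant}
In Context \ref{ctx:group}, there is a $G\rtimes\Gamma$-equivariant homeomorphism $\Theta$ as in Theorem \ref{thm:family}(2). The assertion on completed local rings also holds for the fixed subscheme $R^\Gamma$.
\end{prop}

\begin{proof}
After shrinking, we may assume that $S$ is affine, with \'etale coordinates $s_1,\dots,s_e$ vanishing at $s$. Let $\Delta$ be a coordinate ball centered at $s$, and set $s_0:=t$.

\medskip\noindent\emph{Step 1: local vector fields.}
By (M1), the quotient $M/\Gamma$ has a $\Gm$-linearized ample line bundle. It is therefore covered by $\Gm$-stable affine open subsets. Let $(M_\alpha)$ be the preimages in $M$ of finitely many of these that cover, and let $R_\alpha\subset R$ be the preimage of $M_\alpha$. The $R_\alpha$ are affine. The map
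\[
{\rm Der}_{\cO(\fr)}(\cO(R_\alpha))\longrightarrow\cO(R_\alpha)^{e+1},\qquad v\mapsto(v(s_0),\dots,v(s_e)),
\]
is surjective. Indeed, this can be checked \'etale locally, where it follows from Theorem \ref{thm:family}(1).

With the evident weights, this is a morphism of rational representations of the reductive group $(G\rtimes\Gamma)\times\Gm$. Hence there are $G\rtimes\Gamma$-invariant derivations $v_{\alpha,0},\dots,v_{\alpha,e}$ such that
\[
v_{\alpha,i}(s_j)=\delta_{ij},\qquad v_{\alpha,i}(\res)=0,
\]
with $v_{\alpha,0}$ homogeneous of degree $-1$ and the others of degree $0$. They induce derivations on $M_\alpha$. For $u=(u_0,\dots,u_e)\in\C\times\Delta$, set $v_\alpha(u):=\sum_i u_iv_{\alpha,i}$.

\medskip\noindent\emph{Step 2: the flow on $M$.}
We use Notation \ref{notn:bar}. On $M_\alpha\times\A^1$, consider the derivation
\[
u_0\,w\,v_{\alpha,0}+\sum_{i\ge1}u_iv_{\alpha,i}.
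\]
It kills $w$ and has degree zero. So it descends to the open subset $\overline M_\alpha\subset\overline M$ which is the image of $M^*\cap(M_\alpha\times\A^1)$. There it extends $v_\alpha(u)$, and we keep the same name for it. It preserves the ideal of the reduced boundary $\overline M\setminus M$, because in characteristic zero a derivation that preserves an ideal preserves its radical.

Choose a $\Gamma$-invariant smooth partition of unity $(\chi_\alpha)$ on $\overline M$ subordinate to $(\overline M_\alpha)$, and set
\[
\xi(u):=\sum_\alpha\chi_\alpha v_\alpha(u).
\]
An integral curve of $\xi(u)$ that starts above $s$ projects to the segment $\sigma\mapsto\sigma\cdot(u_1,\dots,u_e)$ in $\Delta$. Since $\overline M$ is proper over $S$, the curve exists for $0\le\sigma\le1$. By Lemma \ref{lemma:flow}(b), it stays in $M$ if it starts in $M$. The time-one flow of $\xi(u)$ thus maps the fiber of $M$ over $(0,s)$ to the fiber over $u$. By the same argument, the flow of $-\xi(u)$ provides an inverse.

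\medskip\noindent\emph{Step 3: the flow on $R$.}
Pull back the $\chi_\alpha$ to $R$. The same formula defines a $G\rtimes\Gamma$-invariant field $\xi(u)$ on $R$, whose integral curves project to integral curves on $M$. We claim that they exist as long as their projections do.

Let $\gamma:[0,\sigma_0)\to R(\C)$ be an integral curve whose projection converges to $x\in M$ as $\sigma\to\sigma_0$. Choose a point in the closed orbit above $x$. Choose an open neighborhood $W$ of this point and $\eta>0$ such that the integral curves starting in $W$ exist for time $\eta$. By invariance, the same holds on $G\cdot W$.

The open set $G\cdot W$ contains the whole fiber above $x$, since every orbit in this fiber has the closed orbit in its closure. A good quotient maps $G$-stable subsets that are closed in the classical topology to closed subsets \cite{Nee85, Sch89}. So $G\cdot W$ contains the preimage of a neighborhood of $x$. Hence $\gamma(\sigma)\in G\cdot W$ for $\sigma$ close to $\sigma_0$, and $\gamma$ extends past $\sigma_0$. This proves the claim.

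\medskip\noindent\emph{Step 4: conclusion.}
Let $\Theta(z,u)$ be the image of $z\in R_0$ under the time-one flow of $\xi(u)$. By Lemma \ref{lemma:flow}(a), $\Theta$ and its inverse are continuous. By construction $\Theta$ is equivariant, commutes with $\res$, and covers the trivialization of $M$ from Step 2.

The $\Gamma$-invariant derivations $v_\alpha(u)$ preserve the ideal of $R^\Gamma$. The assertions on local rings now follow from Lemma \ref{lemma:flow}(c), applied to $R$, $M$ and $R^\Gamma$, with $g=(s_0,\dots,s_e)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:naht}]
Apply Theorem \ref{thm:family} with $S=\Spec\C$ and with a nonempty set of marked points containing $Y$. An equivariant homeomorphism preserves closed orbits and stabilizers. These correspond to polystable objects and their automorphism groups.
\end{proof}

\begin{remark}
Parabolic bundles with rational weights correspond to equivariant bundles on a ramified cover \cite{Bis97}. Through this dictionary, Proposition \ref{prop:equivariant} applies to parabolic objects with vanishing parabolic Chern classes. On a curve with $D\neq\emptyset$, any degree can be offset by one rational weight. This is how the complex moduli spaces of \cite{dCH22} fit into our setting.
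\end{remark}

\section{Isosingularity and specialization}\label{sec:appl}

\subsection{Singularities of representation schemes}

The vanishing of the Chern classes is a strong condition on a logarithmic connection. We show that it nevertheless excludes no local system, once ramified covers are allowed.

\begin{thm}\label{thm:betti}
Let $U_0$ be a smooth connected complex quasiprojective variety of positive dimension, and let $\rho:\pi_1(U_0)\to\GL_r(\C)$ be any representation. Then there exist a pair $(X,D)$, a finite group $\Gamma$ acting on it with $(X\setminus D)/\Gamma=U_0$, and a framed $\Gamma$-equivariant semistable logarithmic Higgs bundle $z\in R_0^\Gamma$ with vanishing Chern classes, such that
\[
\widehat\cO_{\Hom(\pi_1(U_0),\GL_r),\,\rho}\ \simeq\ \widehat\cO_{R_0^\Gamma,\,z}.
\]
\end{thm}

\begin{lemma}\label{lemma:irrational}
Let $K\subset\C$ be a $\Q$-vector subspace with $K\cap\Q=0$. Let $E$ be a vector bundle with a logarithmic connection on a pair $(X,D)$ over $\C$. If all eigenvalues of its residues $N_j$ lie in $K$, then $E$ is semistable and has vanishing Chern classes.
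\end{lemma}

\begin{proof}
For a saturated $\nabla$-stable subsheaf $E'\subset E$, the residue formula gives
\[
c_1(E')=-\sum_j\tr(N_j|E')\,[D_j].
\]
This class is rational and lies in $K\otimes_\Q H^2(X,\Q)$, so it is zero. Hence $E$ is semistable and $c_1(E)=0$. By Theorem \ref{thm:langer}, it remains to show that $\ch_2(E)$ vanishes on a general complete intersection surface.

So assume that $X$ is a surface. We write $\sum_{i,x}$ for the sum over $i\neq j$ and $x\in D_i\cap D_j$. The residue formula in degree two \cite{Oht82}, \cite[Appendix B]{EV86} reads
\begin{equation}\label{eq:ch2}
2\ch_2(E)=\sum_j\Bigl(\tr(N_j^2)\,D_j^2+\sum_{i,x}\tr(N_iN_j\,|\,E_x)\Bigr).
\end{equation}

Let $E_{j,a}\subset E|_{D_j}$ be the generalized eigenbundle of $N_j$ for the eigenvalue $a$. It is stable under the action of $T_X(-\log D)$, which commutes with $N_j$. Choose nonzero rational sections of $\det E_{j,a}$ and of $\cO(D_j)|_{D_j}$, where $\cO(D_j)$ carries the connection $d$. Their connection forms $\omega$ and $\omega'$ are rational sections of $\Omega^1_X(\log D)|_{D_j}$, with residues $a\rk E_{j,a}$ and $-1$ along $D_j$. Hence $\omega+(a\rk E_{j,a})\,\omega'$ is a rational one-form on the curve $D_j$. Its residues sum to zero, which gives
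\[
\deg E_{j,a}+(a\rk E_{j,a})\,D_j^2+\sum_{i,x}\tr\bigl(N_i\,|\,(E_{j,a})_x\bigr)=0 .
\]
Multiply this by $a$, and sum over $a$ and $j$. On $(E_{j,a})_x$, the operator $N_j-a$ is nilpotent and commutes with $N_i$. Comparing with \eqref{eq:ch2}, we get
\[
2\ch_2(E)=-\sum_{j,a}a\deg E_{j,a}\ \in\ K\cap\Q=0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:betti}]
Choose a decomposition $\C=\Q\oplus K$ of $\Q$-vector spaces, and a pair $(X_0,D_0)$ with $U_0=X_0\setminus D_0$. There is an integer $l\geq1$ such that the $l$-th powers of all local monodromy eigenvalues of $\rho$ lie in the group $\exp(2\pi iK)$.

By Kawamata's covering lemma \cite[Thm.~1-1-1]{KMM87}, there is a finite Galois cover $f:X\to X_0$ with $X$ smooth, with $D:=(f^{-1}D_0)_{\rm red}$ a simple normal crossing divisor, and with ramification indices along $D_0$ divisible by $l$. Let $\Gamma$ be its group. We mark the fiber of $f$ above a base point of $U_0$ outside the branch locus.

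Since $K$ injects into $\C/\Z$, Deligne's extension theorem \cite[II.5.4]{Del70} gives an exact $\C$-linear equivalence between two categories: local systems on $X\setminus D$ with local monodromy eigenvalues in $\exp(2\pi iK)$, and logarithmic connections on vector bundles with residue eigenvalues in $K$. The pullback $f^*\rho$ thus extends to a $\Gamma$-equivariant logarithmic connection. By Lemma \ref{lemma:irrational}, it defines a point $z_1$ of the fiber $R_1^\Gamma$ of $R^\Gamma$ at $t=1$.

Let $A$ be a local Artin $\C$-algebra. Being exact and linear, the equivalence matches $A$-flat objects with $A$-flat objects. So the deformations of $z_1$ over $A$ are the framed $\Gamma$-equivariant deformations of $f^*\rho$. Representations of finite groups are rigid, so in any such deformation the stabilizers of points act trivially on the stalks. These deformations therefore descend uniquely to $U_0$. It follows that $\widehat\cO_{R_1^\Gamma,z_1}$ is the completed local ring of the representation scheme at $\rho$. Let $z\in R_0^\Gamma$ be the point that corresponds to $z_1$ under Proposition \ref{prop:equivariant}.
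\end{proof}

\subsection{Specialization in mixed characteristic}

\begin{context}\label{ctx:arith}
Fix a prime $\ell$. Let $B$ be a scheme of finite type over $\Z[1/\ell]$ with $B_\Q$ smooth, and let $(X,D)$ be a pair over $B$. Let $\cM\to\A^1_B$ be the stack of Gieseker semistable torsion-free logarithmic $t$-connections of rank $r$ whose Chern classes vanish in the $\Q_\ell$-cohomology of the geometric fibers. Let $\tau:M\to\A^1_B$ be its moduli space \cite[Thm.~1.1]{Lan21}.
\end{context}

Over $\C$, these are the objects of \S\ref{subs:hodge}. The formation of $M$ commutes with flat base change, and with any base change up to universal homeomorphism \cite[\S5]{Alp14}. Hence the geometric fibers of $\tau$ at $t=0$ and $t=1$ have the \'etale cohomology of the Higgs and de Rham moduli spaces of the fibers of $(X,D)$.

\begin{thm}\label{thm:sp}
In Context \ref{ctx:arith}, there is an integer $N\ge1$ such that the following hold after replacing $B$ with $B[1/N]$, for all $k\ge1$.
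\begin{enumerate}[(a)]
\item The stack $\cM$ is flat over $\A^1_B$.
\item The sheaves $R^i\tau_*(\Z/\ell^k)$ are pullbacks of locally constant sheaves on $B$. Their stalks are the cohomology groups of the geometric fibers of $\tau$.
\item Let $B_{(b)}$ be the strict Henselization of $B$ at a geometric point $b$. For every geometric point $a$ of $\A^1_{B_{(b)}}$, restriction is a ring isomorphism
\[
H^*(M_{B_{(b)}},\Z/\ell^k)\xrightarrow{\ \simeq\ }H^*(M_a,\Z/\ell^k).
\]
\end{enumerate}
In particular, if a geometric point $b'$ specializes to $b$, then there is a commutative square of canonical ring isomorphisms, with coefficients in $\Z/\ell^k$, $\Z_\ell$ or $\overline{\Q}_\ell$:
\[
\begin{array}{ccc}
H^*(\MHig_{X_b})&\xrightarrow{\ \simeq\ }&H^*(\MdR_{X_b})\\[2pt]
\big\downarrow{\scriptstyle sp}&&\big\downarrow{\scriptstyle sp}\\[2pt]
H^*(\MHig_{X_{b'}})&\xrightarrow{\ \simeq\ }&H^*(\MdR_{X_{b'}}).
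\end{array}
\]
\end{thm}

\begin{proof}
Marked sections exist \'etale locally on $B_\C$, so Theorem \ref{thm:family} applies there. Part (a) follows by spreading out.

Let $\mathcal F:=R\tau_*(\Z/\ell)$. Deligne's generic base change theorem \cite[Th.~finitude, 1.9]{SGA4h} states that, over a dense open subset of the base, a direct image with such coefficients is bounded and constructible, and commutes with all changes of that base. We use it twice. Over $\Spec\Z$, it shows that $\mathcal F$ is bounded and constructible after inverting an integer. Together with Noetherian induction, it also gives a finite partition of $\A^1_B$ into locally closed subschemes $T$ such that $R\tau_{T*}(\Z/\ell)$ is bounded and constructible and commutes with every base change of $T$.

By Theorem \ref{thm:family}(2), the map $\tau$ is a topological fiber bundle on complex points. The comparison theorem between \'etale and classical cohomology then gives the following statements over $\Q$.
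\begin{enumerate}[(i)]
\item The cohomology sheaves of $\mathcal F$ are locally constant. Since the affine line is geometrically simply connected in characteristic zero, they are pullbacks of their restrictions to the zero section.
\item For each $T$, the base change morphism $\mathcal F|_T\to R\tau_{T*}(\Z/\ell)$ is an isomorphism.
\end{enumerate}
These are finitely many assertions about constructible sheaves, so they hold over $\Z[1/N]$ for some $N$. This proves (b) for $k=1$.

Pullback along $\A^1_B\to B$ is fully faithful on derived categories of $\Z/\ell^k$-sheaves, because $\ell$ is invertible on $B$. So the pullbacks of locally constant sheaves are closed under kernels, cokernels and extensions. Part (b) follows by induction on $k$, with the same $N$.

The scheme $\A^1_{B_{(b)}}$ is connected and has no higher cohomology with constant $\ell$-primary coefficients. Hence (c) follows from (b) and the Leray spectral sequence. To obtain the square, take for $a$ the four points with $t\in\{0,1\}$ above $b$ and $b'$, and pass to the limit over $k$.
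\end{proof}

Every pair over $\C$ is a geometric fiber of a pair as in Context \ref{ctx:arith}. Theorem \ref{thm:sp} thus gives a cohomological logarithmic NAHT for its reductions in all sufficiently large characteristics.

\end{document}
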